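\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\vre}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Friendly measures and interval exchanges]{Friendly measures and unique ergodicity of exchanges of four intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

An interval exchange is specified by a permutation $\sigma$ of $d$ symbols and a vector $a\in\R^d_+$. One cuts $[0,\sum a_i)$ into intervals $I_1,\dots,I_d$ of lengths $a_1,\dots,a_d$ and rearranges them so that $I_i$ comes in position $\sigma(i)$. We denote the resulting map by $T(a)$, and always take $\sigma$ to be irreducible, that is, to preserve no set $\{1,\dots,k\}$ with $k<d$. A great deal is known about $T(a)$ when $a$ is typical for Lebesgue measure. In applications, however, the lengths depend on a few parameters, and one needs to know what happens on a curve or on some other null set.

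The basic property in question is {\em unique ergodicity}, the uniqueness of the invariant probability measure. Say that $T(a)$ has {\em no connections} if the orbits of the $d-1$ cut points are infinite and pairwise disjoint. Keane \cite{Ke1} proved that this holds when $a$ lies in no rational hyperplane (a linear hyperplane defined over $\mathbb Q$), and that it implies minimality. For $d\le 3$ it also implies unique ergodicity. For $d=4$ it does not \cite{Ke2}, so the set
$$
\NN=\{a: T(a)\text{ has no connections and is not uniquely ergodic}\}
$$
may be nonempty. By the theorem of Masur \cite{Ma1} and Veech \cite{Ve2}, $\NN$ is Lebesgue null. It is nevertheless large: for $\sigma=(4\,3\,2\,1)$, Athreya and Chaika \cite{AC} showed that it meets the three-dimensional simplex $\Delta=\{a\in\R^4_+:\sum a_i=1\}$ in a set of Hausdorff dimension $5/2$.

Minsky and Weiss \cite[\S1.3]{MW} asked on which curves almost every point is uniquely ergodic, and which properties of a measure on $\R^d_+$ ensure that it is carried by uniquely ergodic maps. The model for these questions is diophantine approximation on manifolds. There the appropriate hypothesis is nondegeneracy for a manifold \cite{KM}, and friendliness for a measure \cite{KLW}; the definitions are recalled in \S\ref{sec: measures}. In this paper we answer both questions for $d=4$, the first of them in the analytic category.

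\begin{thm}\label{thm: friendly}
Let $d=4$ and let $\mu$ be a friendly measure on $\R^4_+$ or on $\Delta$. Then $T(a)$ is uniquely ergodic for $\mu$-a.e.\ $a$.
\end{thm}

Volume on a smooth nondegenerate submanifold is friendly, and so are Hausdorff measures on irreducible self-similar sets with the open set condition, however small their dimension \cite{KLW}. In particular, {\em almost every point of every nondegenerate curve in $\R^4_+$ is uniquely ergodic}. Earlier results on curves, described in \S\ref{sec: measures}, require a positivity condition on the tangent vector. There are nondegenerate curves which violate it at every point.

For degenerate manifolds there is an obvious obstruction. Given $a\in\NN$, let $\CC(a)$ be the cone of vectors $\big(\nu(I_1),\dots,\nu(I_4)\big)$, where $\nu$ is a finite nonzero $T(a)$-invariant measure. This is a two-dimensional sector, and all of it lies in $\NN$. It turns out that nothing else can go wrong.

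\begin{thm}\label{thm: analytic}
Let $d=4$ and let $M\subset\R^4_+$ be a connected real analytic submanifold of positive dimension. Then $M\cap\NN$ has positive measure in $M$ if and only if a nonempty open subset of $M$ is contained in $\CC(a)$ for a single $a\in\NN$.
\end{thm}

Thus if $M$ lies in no rational hyperplane and has no such open subset, then almost every point of $M$ is uniquely ergodic. This includes the case of line segments. We do not treat $d\ge5$; see Remark \ref{rem: higher}.

The proof has three parts. In \S\ref{sec: chain} we attach to each $a\in\NN$ a chain of cylinders on a surface of genus two, each of which comes from a short vector in the torus complementary to its predecessor. In \S\ref{sec: nondiv} we use a two-dimensional form of quantitative nondivergence \cite{KM, KLW} to show that if many points of a ball have such a short vector, then they have the same one. In \S\ref{sec: proof} we deduce that points at distance $r$ typically share at least a constant times $\log(1/r)$ cylinders. The corresponding linear forms in $a$ decay faster than exponentially along the chain, and a friendly measure cannot stay so close to a hyperplane.

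\section{Geometric description of the exceptional set}\label{sec: chain}

From now on $d=4$. Put $\tau_i=\sigma(i)-i$. Let $X(a)$ be the translation surface glued from the polygon whose upper sides are the vectors $(a_i,\tau_i)$ in their natural order, and whose lower sides are the same vectors in the order prescribed by $\sigma$ \cite{Ma1}. Then $T(a)$ is the return map of the vertical flow to the horizontal diagonal, and connections correspond to vertical saddle connections. If $X(a)$ is a torus then $\NN$ is empty. So we assume that it has genus two, in which case it has a single cone point, of angle $6\pi$.

The sides of the polygon identify $H=H_1(X(a),\Z)$ with $\Z^4$, independently of $a$. We regard $\gamma\in H\otimes\R$ as a linear form on $\R^4$ and write $y(\gamma)=\gamma(\tau)$. The holonomy of $\gamma$ on $X(a)$ is then $\big(\gamma(a),y(\gamma)\big)$. Denote by $\langle\cdot,\cdot\rangle$ the intersection form. If $A\subset H$ is generated by $e_1,e_2$ with $\langle e_1,e_2\rangle=1$, put
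$$
s_A(b)=e_1(b)y(e_2)-e_2(b)y(e_1),\qquad b\in\R^4.
$$
This linear form depends only on $A$.

For $a\in\NN$ we use the following classical facts \cite{Ka, Ve1}. Invariant measures of $T(a)$ are nonatomic, have full support, and are determined by their vectors in $\CC(a)$. There are exactly two ergodic ones up to scaling, and the plane $V(a)$ spanned by $\CC(a)$ is Lagrangian for the cup product on $\R^4=H^1(X(a),\R)$. If $b\in\CC(a)$, then $T(b)$ is conjugate to $T(a)$ by an increasing homeomorphism, so that $b\in\NN$ and $\CC(b)=\CC(a)$.

Chains of splittings were used by Cheung and Masur \cite{CM} to construct nonergodic flows in genus two; see also \cite{Ke2, AC}. We need a statement in the converse direction.

\begin{prop}\label{prop: chain}
For every $a\in\NN$ there are classes $v_k\in H$, subgroups $A_k\subset H$ as above, and primitive classes $u_k\in A_k$ with $y(u_k)>0$ $(k\ge0)$, such that the following hold, with $s_k=s_{A_k}$ and $y_k=|y(v_k)|$.
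\begin{itemize}
\item[(a)] $v_{k+1}=\pm u_k$. The group $A_{k+1}$ is determined by $(v_k,A_k,u_k)$, by a rule which does not depend on $a$, and $v_k,v_{k+2}$ are linearly independent elements of it.
\item[(b)] For every $b\in\CC(a)$ the sequence $s_k(b)$ is bounded, and
$$
0<v_{k+1}(b)\le v_k(b),\qquad v_k(b)\,y_{k+1}\le s_k(b).
$$
\item[(c)] $v_{k+1}(a)/v_k(a)\to0$ along even $k$, and $v_k(a)y_{k+1}/s_k(a)\to0$ along odd $k$.
\item[(d)] $y_{k+1}/y_k\to\infty$. The forms $u_k/y(u_k)$ converge along even $k$ and along odd $k$, and the common kernel of the two limits is $V(a)$.
\end{itemize}
\end{prop}

These properties persist when an even number of initial terms is deleted. Note also that (b) and (c) imply
\begin{equation}\label{eq: superexp}
v_k(a)^{1/k}\to0 .
\end{equation}

Lebesgue measure may well be ergodic for $T(a)$, so we pass to a surface on which both ergodic measures are visible. Let $m_1,m_2$ span the two extreme rays of $\CC(a)$, normalized by $\area X(m_i)=1/2$, and put $m=m_1+m_2$ and $X=X(m)$. Up to a null set, $X$ is the union of two ergodic components $X_1,X_2$ of the vertical flow, each of area $1/2$. A vector $b=c_1m_1+c_2m_2\in\CC(a)$ defines the transverse measure
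$$
\nu_b=(c_11_{X_1}+c_21_{X_2})\,|dx|.
$$
It gives positive mass to every transverse arc, and $\gamma(b)$ is the signed $\nu_b$-measure of a loop representing $\gamma$. Put $g_t=\operatorname{diag}(e^t,e^{-t})$.

A maximal cylinder is {\em simple} if each of its two boundary components is a single saddle connection. We recall from \cite[\S7]{Mc} how these arise on a genus two surface with one cone point. The hyperelliptic involution maps every maximal cylinder to itself. A saddle connection which it does not preserve bounds, together with its image, a simple cylinder $Z$. The complement of a simple cylinder $Z$ is a flat torus cut along an embedded segment, the {\em slit}, whose two sides are the boundary components of $Z$.

We denote by $v(Z)\in H$ the core class of $Z$, oriented so that its value at $m$ is positive, and by $A(Z)\subset H$ the homology of the slit torus. This group is the orthogonal complement of $v(Z)$ and any saddle connection crossing $Z$. The area of the torus is $s_{A(Z)}(m)$.

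The first lemma is a variant of the argument behind Masur's criterion \cite{Ma2}.

\begin{lem}\label{lem: pure}
Let $t_n\to\infty$, and let $U_n\subset X$ be sets which, viewed in $g_{t_n}X$, are of one of the following kinds:
\begin{itemize}
\item[(i)] embedded rectangles with horizontal and vertical sides of fixed lengths;
\item[(ii)] cylinders of bounded circumference;
\item[(iii)] complements of simple cylinders of bounded circumference.
\end{itemize}
Then $\min_{i}\area(U_n\cap X_i)\to0$.
\end{lem}

\begin{proof}
Suppose that along a subsequence both areas are at least $\vre>0$.

(i) Choose a continuous function on $X$ with different means over $X_1$ and $X_2$. By the theorems of Birkhoff and Egorov, its forward and backward averages converge uniformly on a subset of $X_i$ whose complement in $X_i$ has area less than $\vre$. Take a point of $U_n$ in each of these two subsets, and consider the vertical segments crossing $U_n$ through them. In $X$ their common length tends to infinity, so the averages along them tend to the two different means. But the distance between the segments tends to zero, a contradiction.

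(ii) There are no vertical cylinders, so after increasing $t_n$ we may assume that the circumference is at least $1$ and still bounded. Since the area is between $\vre$ and $1$, a subsequence of the $U_n$ converges to an open flat cylinder $U$. As $U$ is connected, all of it but a set of area less than $\vre/2$ is covered by finitely many open rectangles whose closures lie in $U$ and whose union is connected. For large $n$ these rectangles embed in $U_n$ with nearly the same overlaps. By (i), along a further subsequence each of them lies in one of $X_1,X_2$ up to area $o(1)$. Overlapping rectangles must select the same component, hence all of them do, a contradiction.

(iii) If the systoles of the tori are bounded below, a subsequence converges to a flat torus with a segment removed. The segment may cover a closed geodesic, but its complement is connected in any case, and we argue as in (ii). If the systoles tend to zero along a subsequence, then the shortest closed geodesics which meet the slit cover area $o(1)$. The remaining ones form a cylinder, to which (ii) applies.
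\end{proof}

By a theorem of Smillie and Vorobets \cite{Sm, Vo}, there is $L\ge1$ such that every $g_tX$ has a maximal cylinder of circumference at most $L$. For large $t$ this cylinder is not dense, by Lemma \ref{lem: pure}(ii). So one of its boundary saddle connections has the cylinder on one side only. This saddle connection is not preserved by the involution, and therefore bounds a simple cylinder.

Call a simple cylinder $Z$ {\em admissible} if $v=v(Z)$ satisfies $v(m)|y(v)|\le L^2$. We have just shown that there are admissible cylinders with $\eta=v(m)$ arbitrarily small. In $g_tX$ with $t=-\log\eta$, the core of $Z$ has holonomy $(1,\xi)$, where $\xi=\eta y(v)$ is bounded. Hence parts (ii) and (iii) of Lemma \ref{lem: pure} give
\begin{equation}\label{eq: half}
\min_i\,\area(Z\,\triangle\,X_i)\to0\quad\text{as }\eta\to0,\ Z\text{ admissible}.
\end{equation}

In the torus complementary to $Z$, follow the vertical trajectory downwards from each endpoint of the slit until it hits the slit. This happens at an interior point, since the flow on $X$ is minimal and has no saddle connections. Closing up along the upper side of the slit we get two loops $u,w\in A(Z)$, which we orient upwards. Use the area-preserving linear coordinates in which $\gamma$ has holonomy
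$$
\big(\gamma(m)/\eta,\ \eta y(\gamma)-y(v)\gamma(m)\big),
$$
so that the slit is horizontal of length $1$. Let $(p,h)$ and $(p',h')$ be the holonomies of $u$ and $w$, named so that $0<h\le h'$. By the three gap theorem, $u,w$ is a basis of $A(Z)$,
\begin{equation}\label{eq: gaps}
pp'<0,\qquad |p|,|p'|<1<|p|+|p'|,
\end{equation}
and the torus is the union of three rectangles standing on the slit. Their widths are $1-|p|$, $1-|p'|$, $|p|+|p'|-1$, and their respective heights are $h$, $h'$, $h+h'$. In particular the torus has area $|p|h'+|p'|h$.

\begin{lem}\label{lem: next}
As $\eta\to0$ with $Z$ admissible, $p\to0$, $h\to0$ and $|p|h'\to1/2$. For small $\eta$, the closed geodesics of class $u$ in the torus which miss the slit form an admissible cylinder $Z'$. One has $v(Z')=\pm u$ and
\begin{equation}\label{eq: rule}
A(Z')=\{u,\ e-v\}^\perp\quad\text{for any }e\in A(Z)\text{ with }\langle e,u\rangle=1 .
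\end{equation}
\end{lem}

\begin{proof}
Suppose that along a sequence with $\eta\to0$, one of the three rectangles has both its width and its height bounded below. Beneath its base lies $Z$, whose vertical cross sections have length $\area Z\to1/2$. Since $\xi$ is bounded, $g_tX$ contains a square of fixed size centered on this base, with one half in $Z$ and the other outside. By \eqref{eq: half} this contradicts Lemma \ref{lem: pure}(i).

The widths add up to $1$, so the smallest height $h$ tends to zero. The area of the torus tends to $1/2$, hence $|p|h'\to1/2$ and $h'$ is bounded below. Therefore the last two widths tend to zero, and so does their sum $|p|$.

The closed geodesics of class $u$ which meet the slit cover area $h$. So for small $\eta$ the others form a cylinder $Z'$, bounded by one loop at each endpoint of the slit. It is simple, and it is admissible because $|u(m)y(u)|=|p|\,|h+\xi p|\to0$. Finally, $Z'$ is crossed by a saddle connection going from the right endpoint of the slit to the left one. Preceded by a side of the slit, it becomes a loop $e$ in the slit torus with $\langle e,u\rangle=1$. Thus its class is $e-v$. Since such an $e$ is unique modulo $u$, \eqref{eq: rule} follows.
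\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: chain}]
Start from an admissible $Z_0$ with $\eta$ small, and let $Z_{k+1}=Z_k'$. Put $v_k=v(Z_k)$ and $A_k=A(Z_k)$, and give the index $k$ to the other objects attached to $Z_k$. Since $\eta_{k+1}=|p_k|\eta_k\le\eta_k/2$, the construction continues indefinitely, and Lemma \ref{lem: next} gives
\begin{equation}\label{eq: limits}
\frac{\eta_{k+1}}{\eta_k}\to0,\qquad \eta_ky(u_k)\to0,\qquad \eta_{k+1}y(w_k)\to\frac12 .
\end{equation}
By \eqref{eq: rule}, $A_{k+1}$ contains $v_k$. It also contains $v_{k+2}=\pm u_{k+1}$. These two classes are primitive and $\eta_{k+2}<\eta_k$, so they are independent. This proves (a).

It follows that
$$
\tfrac12-o(1)=s_k(m)\le\eta_{k-1}y_{k+1}+\eta_{k+1}y_{k-1}=\eta_{k-1}y_{k+1}+o(1).
$$
Since $\eta_{k-1}y_k\to0$, we get $y_{k+1}/y_k\to\infty$. In the expression $h_k=\eta_ky(u_k)-y(v_k)u_k(m)$ the first term therefore dominates, and so $y(u_k)>0$ for large $k$. By \eqref{eq: limits}, also $y(w_k)\ge y(u_k)$ for large $k$. We delete initial terms so that both inequalities hold for all $k$.

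Let $b\in\CC(a)$. Each of $u_k,w_k$ consists of a vertical segment and an arc of the upper side of the slit. By \eqref{eq: gaps} these two arcs have opposite directions and together cover that side. Taking $\nu_b$-measures, we find
$$
0<v_{k+1}(b)=|u_k(b)|\le v_k(b)\le|u_k(b)|+|w_k(b)|
$$
and
\begin{equation}\label{eq: area}
s_k(b)=|u_k(b)|\,y(w_k)+|w_k(b)|\,y(u_k)\ge v_k(b)\,y_{k+1}.
\end{equation}
As $\nu_b$ is at most a constant times $\nu_m$, the same formula bounds $s_k(b)$ by a constant times $s_k(m)\le1$. This proves (b).

Write $a=c_1m_1+c_2m_2$, numbering the components so that $c_1\ge c_2$. Consecutive cylinders are disjoint. So by \eqref{eq: half}, after a shift of the index, $Z_k$ approaches $X_1$ along even $k$ and $X_2$ along odd $k$. We have $v_k(a)\le c_1\eta_k$ for all $k$. All vertical cross sections of $Z_k$ have the same length, so $v_k(a)/\eta_k\to c_1$ along even $k$. With \eqref{eq: limits} this gives the first half of (c). For odd $k$, \eqref{eq: area} and \eqref{eq: limits} yield
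$$
s_k(a)\ge v_{k+1}(a)y(w_k)\to c_1/2,\qquad v_k(a)y_{k+1}\le c_1\eta_ky(u_k)\to0,
$$
which gives the second half.

It remains to find the limits in (d). The vertical cross sections of $Z_{k+1}$ have length $(\frac12+o(1))/\eta_{k+1}$, and $\eta_{k+1}y(u_k)\to0$. So for all points of $Z_{k+1}$ outside a set of area $o(1)$, the trajectory of length $y(u_k)$ stays in $Z_{k+1}$. A horizontal segment of length $\eta_{k+1}$ closes it up to a loop of class $u_k$. Represent a basis of $H^1(X,\R)$ by smooth closed forms vanishing near the cone point, and apply Birkhoff's theorem to their integrals along trajectories. We find that $u_k/y(u_k)$ tends to the asymptotic cycle of $X_1$ along odd $k$, and to that of $X_2$ along even $k$. These cycles are Poincar\'e dual to nonzero multiples of $m_1$ and $m_2$. Since $V(a)$ is Lagrangian, their common kernel is $V(a)$.
\end{proof}

\section{Curves, measures and unique ergodicity}\label{sec: measures}

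Almost everywhere unique ergodicity has been established for the following one-parameter families:
\begin{itemize}
\item[(a)] the directional flows on a fixed translation surface, with respect to Lebesgue measure on directions \cite{KMS}, or a measure satisfying a decay condition \cite{Ve3};
\item[(b)] lines and curves whose tangent vectors satisfy a positivity condition, among them $(s,s^2,\dots,s^d)$ for $\sigma(i)=d+1-i$ \cite{MW};
\item[(c)] curves arising from billiards bounded by confocal conics \cite{Fr}, and from Hamiltonian systems with impacts \cite{FR}.
\end{itemize}
These results are not limited to four intervals, but in each of them the curve is modelled on horocycles. By \cite{MW}, this means that the tangent vector pairs with the same nonzero sign against all invariant measures. For a curve $a(s)$ it requires in particular that $Q(a,a')\ne0$, where
$$
Q(a,b)=\sum_{i<j,\ \sigma(i)>\sigma(j)}(a_ib_j-a_jb_i)
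$$
is, up to sign, the cup product.

Nondegeneracy does not imply this. Recall that a smooth map into $\R^n$ is {\em nondegenerate} if at almost every point its partial derivatives of positive order span $\R^n$. The cubic $(1,s,s^2,s^3)$ is orthogonal to its derivative for the symplectic form $dx_1\wedge dx_4-3\,dx_2\wedge dx_3$. A linear change of variables takes this form to $Q$, and a point of the cubic to any given point of $\Delta$. After rescaling we obtain a nondegenerate curve in $\Delta$ through that point with $Q(a,a')\equiv0$.

We now recall the terminology of \cite{KLW}. Let $\mu$ be a locally finite Borel measure on an open set $U\subset\R^n$. All balls are open and centered in $\supp\mu$, and $tB$ is the ball concentric with $B$ of $t$ times the radius. We write $\|\varphi\|_B$ for the supremum of $|\varphi|$ on $B\cap\supp\mu$. The measure is {\em $D$-Federer} on $U$ if $\mu(3B)\le D\mu(B)$ whenever $3B\subset U$. A function $\varphi$ is {\em $(C,\alpha)$-good} on $U$ if
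\begin{equation}\label{eq: good}
\mu\big(\{z\in B:|\varphi(z)|<\vre\|\varphi\|_B\}\big)\le C\vre^\alpha\mu(B)
\end{equation}
for all balls $B\subset U$ and all $\vre>0$. We always take $C,D\ge1$.

A measure is {\em friendly} if it vanishes on affine hyperplanes, and almost every point has a neighborhood on which, for some $C,\alpha,D$, the measure is $D$-Federer and all affine functions are $(C,\alpha)$-good. For a measure on $\Delta$ this is understood in the affine span of $\Delta$.

Both of our theorems are consequences of the following one.

\begin{thm}\label{thm: main}
Let $\mu$ be $D$-Federer on $U$, and let $f:U\to\R^4_+$ be a Lipschitz map such that $\ell\circ f$ is $(C,\alpha)$-good on $U$ for every linear form $\ell$. Let $B_0$ be a ball with $3B_0\subset U$, and let $W$ be the linear span of $f(B_0\cap\supp\mu)$. Then
$$
\mu\big(\{z\in B_0: f(z)\in\NN,\ W\not\subset V(f(z))\}\big)=0 .
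$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm: friendly} assuming Theorem \ref{thm: main}]
Let $f$ be the inclusion. Countably many balls $B_0$ as in Theorem \ref{thm: main} cover a set of full measure. Since $\mu$ vanishes on hyperplanes, $W=\R^4$ for each of them, and so $\mu(\NN)=0$. For the same reason almost every $a$ lies in no rational hyperplane, and then $T(a)$ has no connections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: analytic} assuming Theorem \ref{thm: main}]
The condition is sufficient because $\CC(a)\subset\NN$. For the converse, let $f$ be an analytic chart of $M$, and let $1,\varphi_1,\dots,\varphi_l$ be a basis of the span of $1,f_1,\dots,f_4$. The derivatives of $(\varphi_1,\dots,\varphi_l)$ span $\R^l$ at every point. So by \cite[Proposition 3.4]{KM} the hypotheses of Theorem \ref{thm: main} hold locally for Lebesgue measure. By analyticity $W$ is the span of $M$. Hence $W\subset V(a)$ for almost every $a\in M\cap\NN$.

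Suppose $M\cap\NN$ has positive measure. If $\dim W=1$, then $M$ lies on the ray through such a point $a$, and so in $\CC(a)$. Otherwise $W=V(a)$ for almost every $a\in M\cap\NN$. The corresponding cones are sectors in $W$, any two of which are equal or disjoint, so there are countably many of them. One of them meets $M$ in positive measure. Its two boundary rays meet $M$ in measure zero, so $M$ meets its interior.
\end{proof}

\section{Nondivergence in the complementary torus}\label{sec: nondiv}

For the rest of the paper $\mu$ and $f$ are as in Theorem \ref{thm: main}, and we abbreviate $\ell(f(z))$ to $\ell(z)$. For an arbitrary set, $\mu$ denotes outer measure, so no questions of measurability will arise. Let $N$ be the multiplicity in the Besicovitch covering theorem for $\R^n$.

If $B\subset U$ and $0<\rho\le1$, then $\mu(\rho B)\ge D^{-1}\rho^{\log_3D}\mu(B)$. Comparing this with \eqref{eq: good}, we find $c_0>0$ and $\kappa\ge1$ such that
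\begin{equation}\label{eq: doubling}
\|\ell\|_{\rho B}\ge c_0\rho^\kappa\|\ell\|_B\quad\text{for every linear form }\ell .
\end{equation}

The next lemma adapts the covering argument of \cite{KM, KLW} to planar lattices of varying covolume. Its hypothesis is the information contained in parts (b) and (c) of Proposition \ref{prop: chain}.

\begin{lem}\label{lem: common}
For every $\theta\in(0,1)$ there are $c\in(0,1/2]$ and $\vre>0$ with the following property. Let $B$ be a ball with $7B\subset U$, let $v\in H$ and $s=s_A$, and let $(\vre_1,\vre_2)$ be either $(\vre,1)$ or $(1,\vre)$. Let $F\subset B\cap\supp\mu$ satisfy $\mu(F)\ge\theta\mu(B)$. Suppose that for each $z\in F$ we have $v(z)>0$ and are given a primitive $u_z\in A$ with
$$
|u_z(z)|\le\vre_1v(z),\qquad 0<v(z)\,y(u_z)\le\vre_2s(z).
$$
Then $u_z$ is the same for all points of
$$
F^*=\{z\in F: v(z)\ge c\|v\|_B,\ s(z)\ge c\|s\|_B\},
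$$
and $\mu(F^*)\ge\mu(F)/2$.
\end{lem}

\begin{proof}
Choose $c\le1/2$, $R\ge2$ and $\vre$ so that
$$
2Cc^\alpha\le\theta/2,\qquad CND^2(2/R)^\alpha<\theta/2,\qquad 2R\vre<c^2 .
$$
The first condition and \eqref{eq: good} give $\mu(F^*)\ge\mu(F)/2$. For $z\in F^*$ we have
$$
|u_z(z)|\le P:=\vre_1\|v\|_B,\qquad y(u_z)\le Y:=\frac{\vre_2\|s\|_B}{c\|v\|_B}.
$$
We claim that
\begin{equation}\label{eq: unique}
z,z'\in F^*,\quad |u_z(z')|\le RP\quad\Longrightarrow\quad u_z=u_{z'} .
\end{equation}
Indeed, $u_z(z')y(u_{z'})-u_{z'}(z')y(u_z)=\langle u_z,u_{z'}\rangle\,s(z')$. The left side has absolute value at most $2RPY=2R\vre\|s\|_B/c<s(z')$. So the two classes are proportional. They are primitive and $y$ is positive on both, so they are equal.

By \eqref{eq: unique} it suffices to find $z\in F^*$ with $\|u_z\|_B\le RP$. Suppose there is none. For $z\in F^*$ let $B_z$ be the largest ball centered at $z$, of radius at most twice that of $B$, with $\|u_z\|_{B_z}\le RP$. Its radius is positive by continuity. It is less than twice that of $B$, since $B_z\not\supset B$. Hence $B_z\subset3B$ and $\|u_z\|_{3B_z}>RP$. By \eqref{eq: unique}, $|u_z|\le P$ on $F^*\cap B_z$, and so
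$$
\mu(F^*\cap B_z)\le C(2/R)^\alpha\mu(3B_z)\le CD(2/R)^\alpha\mu(B_z).
$$
Summing over a subcover of $F^*$ of multiplicity at most $N$, we obtain
$$
\mu(F^*)\le CND(2/R)^\alpha\mu(3B)<\theta\mu(B)/2,
$$
a contradiction.
\end{proof}

\section{Passing from one scale to the next}\label{sec: proof}

In order to apply Lemma \ref{lem: common} repeatedly without losing points, we need the forms $v_k$ and $s_k$ to be nearly constant on a ball. This does not follow automatically from shrinking the ball by a bounded factor, since a friendly measure may look like a thin slab over many scales. The next lemma shows that it does follow once two further members of the chain are under control.

\begin{lem}\label{lem: stable}
Let $a\in\NN$, with a chain as in Proposition \ref{prop: chain}, and let $K\ge1$. There is $\delta>0$ such that the following holds for all large $k$. Let $\PP_k$ be the set of $b\in\R^4$ with
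$$
|b-a|\le\delta,\qquad |s_k(b)|\le Ks_k(a),\qquad |v_i(b)|\le Kv_i(a)\quad(k\le i\le k+2).
$$
If $b,b'\in\PP_k$ and $\dist(b,\R a)\le\delta\dist(b',\R a)$, then $v_k(b)/v_k(a)$ and $s_k(b)/s_k(a)$ lie in $[3/4,5/4]$.
\end{lem}

\begin{proof}
Constants implied by $\ll$ may depend on $a$, its chain and $K$, but not on $k$, $b$ or $\delta$. Fix $a^*\in\CC(a)$ not proportional to $a$, and write $b\in\PP_k$ as
$$
b=ta+\lambda a^*+e,
$$
where $e$ is Euclidean-orthogonal to $V(a)$. Then $\dist(b,\R a)$ is comparable to $|\lambda|+|e|$. We take $\delta$ small enough that $|t-1|\le1/8$.

By Proposition \ref{prop: chain}(b), $|v_i(e)|\ll v_k(a)+|\lambda|v_k(a^*)$ for $i=k+1,k+2$. So for large $k$, part (d) gives
$$
|e|\ll\frac{|v_{k+1}(e)|}{y_{k+1}}+\frac{|v_{k+2}(e)|}{y_{k+2}}\ll\frac{v_k(a)+|\lambda|v_k(a^*)}{y_{k+1}} .
$$
Part (d) also gives $|v_i|\ll y_i$ for the Euclidean norm of $v_i$. Therefore
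$$
|\lambda|v_k(a^*)\ll v_k(a)+y_k|e|\ll v_k(a)+\frac{y_k}{y_{k+1}}|\lambda|v_k(a^*).
$$
For large $k$ the last term is absorbed by the left side, and we conclude that
\begin{equation}\label{eq: e}
|e|\ll v_k(a)/y_{k+1}.
\end{equation}
In particular $|v_k(e)|=o(v_k(a))$. The group $A_k$ contains the independent classes $v_{k-1}$ and $v_{k+1}$, so the norm of $s_k$ is $\ll y_{k-1}y_{k+1}$. By \eqref{eq: e} and part (b),
$$
|s_k(e)|\ll v_k(a)y_{k-1}\le s_k(a)\,y_{k-1}/y_{k+1}=o(s_k(a)).
$$
Thus for both $\ell=v_k$ and $\ell=s_k$ we have, uniformly in $b\in\PP_k$,
\begin{equation}\label{eq: expansion}
\ell(b)=\big(t+o(1)\big)\ell(a)+\lambda\ell(a^*).
\end{equation}

Since $|\ell(b)|\le K\ell(a)$, it follows that $|\lambda|\ell(a^*)\ll\ell(a)$. By \eqref{eq: e} and part (b), also $|e|\ll\ell(a)$ and $0<\ell(a^*)\ll1$. Hence
$$
\dist(b,\R a)\,\ell(a^*)\ll\ell(a)\quad\text{for every }b\in\PP_k .
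$$
Now let $b,b'$ be as in the statement, and apply this bound to $b'$. The coefficient $\lambda$ of $b$ then satisfies $|\lambda|\ell(a^*)\ll\delta\,\ell(a)$. For small $\delta$ the assertion follows from \eqref{eq: expansion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $E$ be the intersection of the set in question with $\supp\mu$, and suppose that $\mu(E)>0$. Put
$$
\beta=\frac1{4\kappa+4},\qquad \theta_0=\frac{\beta}{4ND},\qquad\theta=\frac{\theta_0}{64D}.
$$
Let $c,\vre$ be given by Lemma \ref{lem: common} for this $\theta$, and let $K=1/c$.

For each $z\in E$ choose a chain for $a=f(z)$. Delete an even number of initial terms, so that the ratios in Proposition \ref{prop: chain}(c) are at most $\vre$ for all $k\ge0$ of the relevant parity, and the conclusion of Lemma \ref{lem: stable} holds for all $k\ge0$. By countable subadditivity we may assume that the pair $(v_0,A_0)$ and the number $\delta$ are the same for all $z\in E$. Put $\rho=\min(c_0,1/3,\delta^2/4)$.

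By the density theorem there is a ball $B_1$ centered in $E$, of arbitrarily small radius $r_1$, with $\mu(E\cap B_1)\ge\mu(B_1)/2$. We take $r_1$ smaller than the radius of $B_0$, and so small that $9B_1\subset U$, that $f(3B_1)$ has diameter at most $\delta$, and that $v_0,s_0$ are positive and vary by a factor at most $2$ on $3B_1$. We replace $E$ by $E\cap B_1$.

Say that a ball $B$ meeting $E$ is {\em $k$-uniform} if for each $i\le k$
\begin{itemize}
\item all points of $E\cap B$ have the same pair $(v_i,A_i)$, and
\item $v_i$ and $s_i$ are positive and vary by a factor at most $2$ on $B\cap\supp\mu$.
\end{itemize}
This property passes to smaller balls meeting $E$. For $z\in E$ and $j\ge0$ write $B^j(z)=B(z,\rho^jr_1)$. Let $k_j(z)$ be the largest $k$ for which $B^j(z)$ is $k$-uniform, and let
$$
d_j(z)=\sup\{\dist(f(z'),\R f(z)):z'\in B^j(z)\cap\supp\mu\}.
$$
The numbers $k_j(z)$ are nonnegative and nondecreasing in $j$. We will obtain incompatible bounds for the measures of the sets
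$$
F_j=\{z\in E:k_{j-1}(z)=k_{j+1}(z),\ d_{j+1}(z)\le\rho^{1/2}d_j(z)\},\qquad j\ge1 .
$$

\medskip
\noindent{\em The lower bound.} Fix $z\in E$ and put $a=f(z)$. Since $W\not\subset V(a)$, Proposition \ref{prop: chain}(d) gives $\max(\|v_{k-1}\|_{B_0},\|v_k\|_{B_0})\ge1$ for large $k$. There is a ball centered at $z$ which contains $B_0$ and lies in $3B_0$. Applying \eqref{eq: doubling} to it, we find $c'>0$ such that
$$
c'\rho^{\kappa j}\le\max\big(\|v_{k-1}\|_{B^j(z)},\|v_k\|_{B^j(z)}\big)\le2v_{k-1}(a)
$$
whenever $k$ is large and $B^j(z)$ is $k$-uniform. In view of \eqref{eq: superexp}, $k_j(z)$ is finite and $k_j(z)=o(j)$. So $k_{j-1}(z)\ne k_{j+1}(z)$ for only $o(J)$ indices $j\le J$.

Next, $d_j(z)$ is the supremum of $\|\ell\|_{B^j(z)}$ over linear forms $\ell$ of norm one vanishing at $a$. Since $W\not\subset\R a$, \eqref{eq: doubling} shows that $d_j(z)>0$ and $d_{j+1}(z)\ge\rho^{\kappa+1}d_j(z)$. Let $n_J$ be the number of $j\in[1,J]$ with $d_{j+1}(z)\le\rho^{1/2}d_j(z)$. As $f$ is Lipschitz,
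$$
\rho^{(\kappa+1)n_J+J/2}\,d_1(z)\le d_{J+1}(z)=O(\rho^J),
$$
so $n_J\ge J/(2\kappa+2)-O(1)$.

Thus for all large $J$ the point $z$ belongs to at least $\beta J$ of the sets $F_1,\dots,F_J$. Outer measure is continuous along increasing unions, and so
\begin{equation}\label{eq: lower}
\liminf_{J\to\infty}\frac1J\sum_{j=1}^J\mu(F_j)\ge\beta\mu(E).
\end{equation}

\medskip
\noindent{\em The upper bound.} Let $z_0\in F_j$ and $B=B^j(z_0)$. We claim that
\begin{equation}\label{eq: local}
\mu(F_j\cap B)<\theta_0\mu(B).
\end{equation}
Put $k=k_{j-1}(z_0)$. Then $3B$ is $k$-uniform. For $z\in F_j\cap B$ we have $B^{j+1}(z)\subset B^{j-1}(z_0)$ and $B^{j+1}(z_0)\subset B^{j-1}(z)$. Hence $k_{j-1}(z)\le k\le k_{j+1}(z)$, that is,
\begin{equation}\label{eq: same k}
k_{j+1}(z)=k\quad\text{for all }z\in F_j\cap B .
\end{equation}

Suppose \eqref{eq: local} fails, so that $G_0=F_j\cap B$ has measure at least $64\theta\mu(3B)$. Apply Lemma \ref{lem: common} to the ball $3B$, the pair $(v_k,A_k)$ and the set $F=E\cap3B$. Here $F^*=F$, by $k$-uniformity. So all points of $E\cap3B$ have the same $u_k$. By Proposition \ref{prop: chain}(a) they have the same $A_{k+1}$, and the same $v_{k+1}$ up to sign.

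We next construct sets $G_0\supset G_1\supset G_2\supset G_3$ such that $\mu(G_i)\ge4^{3-i}\theta\mu(3B)$ and $(v_{k+i},A_{k+i})$ is constant on $G_i$. Given $G_i$, Lemma \ref{lem: common} for $3B$ and this pair produces a subset $G_i^*$, of at least half the measure, on which $u_{k+i}$ is constant. We split $G_i^*$ according to the sign in $v_{k+i+1}=\pm u_{k+i}$, and let $G_{i+1}$ be the larger part. The lemma applies to $G_3$ as well.

Take $z\in G_3^*$ and put $a=f(z)$. Since $z$ lies in $G_1^*$, $G_2^*$ and $G_3^*$, we have $\|\ell\|_{3B}\le K\ell(a)$ for $\ell=s_{k+1},v_{k+1},v_{k+2},v_{k+3}$. Hence $f(B^j(z)\cap\supp\mu)\subset\PP_{k+1}$. Choose $b'$ in this image with $\dist(b',\R a)\ge d_j(z)/2$. Since $z\in F_j$ and $\rho^{1/2}\le\delta/2$, Lemma \ref{lem: stable} applies to every $b\in f(B^{j+1}(z)\cap\supp\mu)$.

It follows that the forms $v_{k+1}$ and $s_{k+1}$ of the point $z$ are positive, and vary by a factor at most $2$, on $B^{j+1}(z)\cap\supp\mu$. At any point of $E\cap B^{j+1}(z)$, the class $v_{k+1}$ is whichever of $\pm u_k$ is positive there, so it is the same as at $z$. Thus $B^{j+1}(z)$ is $(k+1)$-uniform. This contradicts \eqref{eq: same k}, and \eqref{eq: local} is proved.

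Finally, cover $F_j$ with multiplicity at most $N$ by balls $B^j(z_0)\subset3B_1$, where $z_0\in F_j$. By \eqref{eq: local},
$$
\mu(F_j)\le\theta_0N\mu(3B_1)\le2\theta_0ND\,\mu(E)=\beta\mu(E)/2
$$
for every $j\ge1$, contrary to \eqref{eq: lower}.
\end{proof}

\begin{remark}
Theorem \ref{thm: main} uses much less than the vanishing of $\mu$ on hyperplanes. It gives $f(z)\notin\NN$ for almost every $z\in B_0$ as soon as $Q$ does not vanish identically on $W$, and in particular whenever $\dim W\ge3$.
\end{remark}

\begin{remark}\label{rem: higher}
The hypothesis $d=4$ enters through the fact that the complement of a simple cylinder is a slit torus, whose period lattice depends linearly on $a$. This already fails in genus two with two cone points, where the complement is a torus with two holes. We do not know whether Theorem \ref{thm: friendly} holds for all irreducible permutations when $d\ge5$.
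\end{remark}

\begin{thebibliography}{KLW}

\bibitem[AC]{AC} J. S. Athreya and J. Chaika, {\em The Hausdorff dimension of non-uniquely ergodic directions in $\mathcal H(2)$ is almost everywhere $1/2$}, Geom. Topol. {\bf 19} (2015), 3537--3563.

\bibitem[CM]{CM} Y. Cheung and H. Masur, {\em Minimal non-ergodic directions on genus-2 translation surfaces}, Ergodic Theory Dynam. Systems {\bf 26} (2006), 341--351.

\bibitem[Fr]{Fr} K. Fr\c{a}czek, {\em Recurrence for smooth curves in the moduli space and application to the billiard flow on nibbled ellipses}, arXiv:1904.12715.

\bibitem[FR]{FR} K. Fr\c{a}czek and V. Rom-Kedar, {\em Non-uniform ergodic properties of Hamiltonian flows with impacts}, arXiv:2012.07342.

\bibitem[Ka]{Ka} A. Katok, {\em Invariant measures of flows on orientable surfaces}, Dokl. Akad. Nauk SSSR {\bf 211} (1973), 775--778.

\bibitem[Ke1]{Ke1} M. Keane, {\em Interval exchange transformations}, Math. Z. {\bf 141} (1975), 25--31.

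\bibitem[Ke2]{Ke2} M. Keane, {\em Non-ergodic interval exchange transformations}, Israel J. Math. {\bf 26} (1977), 188--196.

\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur and J. Smillie, {\em Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. {\bf 124} (1986), 293--311.

\bibitem[KLW]{KLW} D. Kleinbock, E. Lindenstrauss and B. Weiss, {\em On fractal measures and Diophantine approximation}, Selecta Math. {\bf 10} (2004), 479--523.

\bibitem[KM]{KM} D. Kleinbock and G. A. Margulis, {\em Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. {\bf 148} (1998), 339--360.

\bibitem[Ma1]{Ma1} H. Masur, {\em Interval exchange transformations and measured foliations}, Ann. of Math. {\bf 115} (1982), 169--200.

\bibitem[Ma2]{Ma2} H. Masur, {\em Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}, Duke Math. J. {\bf 66} (1992), 387--442.

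\bibitem[Mc]{Mc} C. T. McMullen, {\em Dynamics of $\mathrm{SL}_2(\R)$ over moduli space in genus two}, Ann. of Math. {\bf 165} (2007), 397--456.

\bibitem[MW]{MW} Y. Minsky and B. Weiss, {\em Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 47} (2014), 245--284; arXiv:1102.4719.

\bibitem[Sm]{Sm} J. Smillie, {\em The dynamics of billiard flows in rational polygons}, in: Dynamical Systems, Ergodic Theory and Applications, Encyclopaedia Math. Sci. {\bf 100}, Springer, 2000.

\bibitem[Ve1]{Ve1} W. A. Veech, {\em Interval exchange transformations}, J. Analyse Math. {\bf 33} (1978), 222--272.

\bibitem[Ve2]{Ve2} W. A. Veech, {\em Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. {\bf 115} (1982), 201--242.

\bibitem[Ve3]{Ve3} W. A. Veech, {\em Measures supported on the set of uniquely ergodic directions of an arbitrary holomorphic 1-form}, Ergodic Theory Dynam. Systems {\bf 19} (1999), 1093--1109.

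\bibitem[Vo]{Vo} Ya. Vorobets, {\em Periodic geodesics on translation surfaces}, preprint, 2003.

\end{thebibliography}

\end{document}
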